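\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{df}{Definition}
\newtheorem{lm}{Lemma}
\newtheorem{cl}{Corollary}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}

\def\R{\mathbb{R}} \def\Z{\mathbb{Z}} \def\PP{\mathbb{P}}
\def\eps{\varepsilon} \def\phi{\varphi}
\def\cB{\mathcal{B}} \def\cD{\mathcal{D}} \def\cE{\mathcal{E}}
\def\cF{\mathcal{F}} \def\cP{\mathcal{P}}
\def\ii{{\tt i}} \def\e{\mathbf{e}} \def\supp{\mathrm{supp}\,}
\def\Pf{\noindent\textbf{Proof: }}

\begin{document}

\title{Typical points of a fractal measure are normal for each non-resonant map
$\beta x+\alpha \bmod 1$ or generalized $\beta$-map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be a piecewise affine interval map with slopes $\pm\beta$, such as
$\beta x+\alpha \bmod 1$ or a generalized $\beta$-map. We show that $\mu$-almost every point
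is normal for $T$ as soon as the magnifications of $\mu$ are non-degenerate and do not
resonate with the period $\log\beta$. No arithmetic condition is put on $\beta$. This removes
the Pisot hypothesis from the equidistribution theorem of Hochman and Shmerkin. We obtain
Host's theorem and the Rudolph--Johnson theorem for every pair of multiplicatively independent
real slopes. We also show that a non-atomic self-similar measure is carried by $\beta$-normal
numbers when one of its ratios is independent of $\beta$. For an arbitrary non-degenerate
measure, the exceptional slopes form a set of Hausdorff dimension zero.
\end{abstract}

\section{Introduction}

Let $\beta>1$. We say that $T:[0,1]\to[0,1]$ is a \textbf{map of slope} $\beta$ if $[0,1]$
can be cut into finitely many intervals, in the interior of each of which $T$ is affine with
derivative $\beta$ or $-\beta$. We write $\lambda$ for Lebesgue measure, and spaces of
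measures always carry the weak$^*$-topology. The statistics of the orbit of $x$ are described
by the empirical measures
\[
\cE_N(x):=\frac1N\sum_{n=0}^{N-1}\delta_{T^nx}.
\]

\begin{df}
A point $x$ is \textbf{normal} for $T$ if every cluster point of $\{\cE_N(x)\}_{N\ge1}$ is
absolutely continuous with respect to $\lambda$.
\end{df}

Such cluster points are $T$-invariant. The main examples are the $\beta$-maps
$T_\beta(x)=\beta x \bmod 1$, the maps $T_{\alpha,\beta}(x)=\beta x+\alpha\bmod 1$ and the
generalized $\beta$-maps, among them the tent maps. Each of these has exactly one absolutely
continuous invariant probability measure, which is its measure of maximal entropy
\cite{Pa,Hof81,Go}. For them, normality means that $\cE_N(x)$ converges to this measure.

Faller and Pfister \cite{FP}, extending a theorem of Schmeling \cite{Sc}, proved that a given
point is normal for $T_{\alpha,\beta}$ for almost all $(\alpha,\beta)$. Such a result says
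nothing about a prescribed map. For a prescribed map, one expects the typical points of a
singular measure $\mu$ to be normal unless $\mu$ is tuned to the scales $\beta^{-n}$. This is
what we prove.

Write $a\not\sim b$ if $\log a/\log b$ is irrational. Cassels \cite{Ca} and Schmidt
\cite{Sch} showed that almost every point of the middle-third Cantor set is normal in each
integer base $b\not\sim3$. Host \cite{Host} proved the same for every ergodic $T_a$-invariant
measure of positive entropy, $a$ and $b$ being coprime. Hochman and Shmerkin \cite{HS} found a
general criterion behind these results, in terms of the spectrum of the flow obtained by
magnifying $\mu$ at a typical point. Their criterion applies to $T_\beta$ when $\beta$ is a
Pisot number, and they left open whether this hypothesis is needed. It is inherited by the
later results on self-similar and self-conformal measures \cite{ABS,BKPW}. The question was
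raised again for Host's theorem by Fishbein \cite[Problem 1.2]{Fi} and for self-similar
measures by Algom \cite[Problem 4.2]{Al}.

The main result of section \ref{sec slope} is Theorem \ref{theo main}. It is a normality
criterion valid for every real $\beta>1$ and every map of slope $\beta$, and it contains the
criterion of Hochman and Shmerkin without the Pisot hypothesis (Corollary \ref{cl HS}). The
magnifications of $\mu$ need not have limiting statistics. This allows us to show in Theorem
\ref{theo zero} that for any non-degenerate measure, for instance any Ahlfors regular measure
of positive dimension, the set
\[
\{\beta>1:\ \text{for some map $T$ of slope $\beta$, the non-normal points have positive
$\mu$-measure}\}
\]
has Hausdorff dimension zero.

In section \ref{sec host} we prove Host's theorem for real slopes (Theorem \ref{theo host}):
\begin{quote}
\emph{If $T$ and $U$ have slopes $\beta\not\sim\gamma$ and $\mu$ is an ergodic $U$-invariant
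measure of positive entropy, then $\mu$-almost every point is normal for $T$.}
\end{quote}
It follows that a singular measure invariant under both maps has zero entropy (Corollary
\ref{cl RJ}). For integer bases this is the theorem of Rudolph and Johnson \cite{Ru,Jo}. For
$\beta$-maps, rigidity under positive entropy was known when one base is a Pisot number
\cite[Corollary 1.11]{HS}, and when one base is an integer and the other has the specification
property \cite{Fi}. Hochman and Shmerkin announced that they hoped to remove the Pisot
hypothesis from their corollary; we know of no published proof. See also the results of
Bertrand-Mathis on weak Bernoulli measures reported in \cite[Section 1.3.2]{HS}, and \cite{Zh}
for certain algebraically related bases, where no entropy assumption is needed.

Section \ref{sec conformal} treats self-conformal measures with arbitrary overlaps (Theorem
\ref{theo conformal}). For example, if $\beta$ is not a rational power of $3$, say
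$\beta=3/2$ or $\beta=\pi$, and $\alpha$ is arbitrary, then almost every point of the
middle-third Cantor set is normal for $T_{\alpha,\beta}$.

The Pisot property is used in \cite{HS} mainly to study convolutions of $T_\beta$-invariant
measures. We replace that part by an entropy inequality for pairs of nearby points
(Proposition \ref{prop phase}). Recovering a scaling parameter from two points goes back to
Furstenberg \cite{Fu}. The fact that this parameter carries no entropy is used by Wu \cite{Wu}
and Austin \cite{Au} for intersections of Cantor sets, and a related renormalization of affine
embeddings appears in \cite{AHW}. The martingale comparison between an orbit and the local
structure of $\mu$ is taken from \cite{HS,Ho22}.

\section{Preliminaries}\label{sec prelim}

We write $\e(t)=e^{2\pi it}$ and $B(x,r)=[x-r,x+r]$. The length of an interval $J$ is $|J|$,
and the image of a measure $\mu$ under a map $g$ is $g\mu$. For $\theta\in[0,1)$ and $p\ge0$
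we put $\theta_p:=\lfloor2^p\theta\rfloor$.

We begin with the coding. Let $T$ have slope $\beta$, with $T$ affine on the intervals
$I_j=(a_j,a_{j+1})$, where $0=a_0<\dots<a_k=1$. Put
\[
S_n:=\{0,1\}\cup\{x:\ T^ix\in\{a_0,\dots,a_k\}\text{ for some }0\le i<n\},\qquad
S:=\bigcup_{n\ge0}S_n .
\]
Each $S_n$ is finite. The components of $[0,1]\setminus S_n$ are the $n$-\textbf{laps}. For
$n\ge1$ they are the non-empty sets
\[
C(w_0\dots w_{n-1}):=\{x:T^ix\in I_{w_i}\text{ for all }i<n\}.
\]
On an $n$-lap $T^n$ is affine with derivative $\pm\beta^n$, so the lap has length at most
$\beta^{-n}$. For $x\notin S$, let $C_n(x)$ be the $n$-lap containing $x$, let $d_n(x)$ be the
distance from $x$ to $S_n$, and let $\ii(x)$ be the itinerary of $x$ through the intervals
$I_j$.

The closure $\Sigma_T$ of the set of itineraries is invariant under the shift $\sigma$. For
$z\in\Sigma_T$, let $z^n:=z_0\dots z_{n-1}$ and let $\phi(z)$ be the common point of the
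closures of the laps $C(z^n)$. The map $\phi$ is continuous and at most two-to-one. For
$x\notin S$ we have $\phi^{-1}(x)=\{\ii(x)\}$ and $T^nx=\phi(\sigma^n\ii(x))$.

If $\nu$ is a probability measure on $\Sigma_T$, then $H_n(\nu)$ is the entropy of $z^n$ under
$\nu$. For invariant $\nu$, the entropy is $h(\nu)=\lim_n H_n(\nu)/n=\inf_n H_n(\nu)/n$. It is
affine and upper semicontinuous, so that $h(\int\rho\,d\Pi(\rho))=\int h(\rho)\,d\Pi(\rho)$
for every distribution $\Pi$ on invariant measures.

Let $\nu$ be ergodic with $h(\nu)>0$, and let $(\Omega,\PP,\sigma)$ be its two-sided
extension. We write $\phi(\omega)$ for $\phi(\omega_0\omega_1\dots)$. Since $\nu$ has no
atoms, $\phi(\omega)\notin S$ almost surely. Let $\nu_\omega$ be the conditional law of
$\phi(\omega)$ given the past $(\omega_i)_{i<0}$, and set
\[
D_m(\omega):=\overline{T^mC(\omega_{-m}\dots\omega_{-1})},\qquad
D(\omega):=\bigcap_{m\ge1}D_m(\omega).
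\]
The intervals $D_m(\omega)$ decrease with $m$. The first lemma is classical in substance (see
\cite{Hof79,Le}); we include the short argument.

\begin{lm}\label{lm past}
Almost surely $\nu_\omega$ has no atoms, and $\phi(\omega)$ lies in $\supp\nu_\omega$ and in
the interior of $D(\omega)$. Moreover $h(\nu)\le\log\beta$, and equality implies
$\phi\nu\ll\lambda$.
\end{lm}

\Pf Let $p(\omega):=\nu_\omega(I_{\omega_0})$. Then $\int-\log p\,d\PP=h(\nu)>0$ and
$\nu_\omega(C_n(\phi(\omega)))=\prod_{i<n}p(\sigma^i\omega)$, which tends to $0$ by Birkhoff's
theorem. Thus $\nu_\omega(\{\phi(\omega)\})=0$ almost surely, which means that $\nu_\omega$
has no atoms. The interval $D(\omega)$ contains $\phi(\omega)$ and depends only on the past.
So it carries $\nu_\omega$, and its endpoints have no mass. This proves the first statement.

Let $q(\omega):=|D(\omega)\cap I_{\omega_0}|/|D(\omega)|=|D(\sigma\omega)|/(\beta|D(\omega)|)$.
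The function $-\log q-\log\beta$ is a coboundary and is bounded below. By Birkhoff's theorem
and recurrence, its integral is $0$. For a fixed past, $p$ and $q$ are probability vectors
indexed by $\omega_0$. Hence $h(\nu)=\int-\log p\le\int-\log q=\log\beta$, with equality only
if $p=q$ almost surely. In that case
\[
\nu_\omega(C_n(\phi(\omega)))=\frac{|D(\sigma^n\omega)|}{\beta^n|D(\omega)|}
\le\frac{|C_n(\phi(\omega))|}{|D(\omega)|}\qquad\forall n\ge1,
\]
so $\nu_\omega\le\lambda/|D(\omega)|$ and $\phi\nu=\int\nu_\omega\,d\PP\ll\lambda$. $\Box$
\medskip

By ergodic decomposition, the last statement of the lemma holds for all invariant measures on
$\Sigma_T$.

We turn to magnifications. Let $\cP$ be the space of probability measures on $[-1,1]$, where
each measure is identified with its image under $y\mapsto-y$. It is compact for the distance
$d$ induced by the Wasserstein distance $W_1$. Let $\cP_0:=\{\xi\in\cP:0\in\supp\xi\}$. Given a
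probability measure $\mu$ on $\R$, $x\in\supp\mu$ and $s\in\R$, the \textbf{scenery}
$\mu_{x,s}\in\cP_0$ is the image of $\mu(\,\cdot\,|B(x,e^{-s}))$ under $y\mapsto e^s(y-x)$. For
$u\ge0$ define $M_u:\cP_0\to\cP_0$ by $M_u\xi:=\xi_{0,u}$. Then $M_u\mu_{x,s}=\mu_{x,s+u}$, and
$M_u$ is continuous at every $\xi$ with $\xi(\{\pm e^{-u}\})=0$.

Set $V_x(s):=-\log\mu(B(x,e^{-s}))$. The upper local dimension $\limsup_sV_x(s)/s$ of a measure
on $\R$ is at most $1$ almost everywhere. By telescoping, for $\mu$-almost all $x$ and all
$a<b$,
\begin{equation}\label{eq annulus}
\limsup_{L\to\infty}\frac1L\int_0^L\big(V_x(s+b)-V_x(s+a)\big)\,ds\le b-a.
\end{equation}
For $F\in C(\cP)$ and $t\in\R$, put
\[
A_L^\mu(x;F,t):=\frac1L\int_0^LF(\mu_{x,s})\,\e(ts)\,ds.
\]

\begin{df}\label{df nondeg}
The measure $\mu$ is \textbf{non-degenerate} if for $\mu$-almost all $x$
\[
\lim_{r\to0}\ \limsup_{L\to\infty}\frac1L\int_0^L\mu_{x,s}([-r,r])\,ds=0.
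\]
It is \textbf{non-resonant} at $\beta$ if for $\mu$-almost all $x$
\[
\lim_{L\to\infty}A^\mu_L(x;F,q/\log\beta)=0\qquad
\forall F\in C(\cP),\ \forall q\in\Z\setminus\{0\}.
\]
\end{df}

A non-degenerate measure has no atoms. In its definition one may replace $\xi([-r,r])$ by the
continuous function $F_r(\xi):=\int\max(0,1-|y|/r)\,d\xi(y)$.

\begin{lm}\label{lm distortion}
Let $x\in\supp\mu$, $0<\eta\le1$ and $B=B(x,e^{1-s})$. Let $g$ be a $C^1$ diffeomorphism of
$\R$ such that $\log|g'|$ stays within $\eta$ of $c:=\log|g'(x)|$ on $B$. If $\mu'$ is a
positive multiple of $g\mu$ on $g(B)$, then
\[
d(\mu'_{g(x),s-c},\mu_{x,s})\le2\eta+4\big(V_x(s+\eta)-V_x(s-\eta)\big).
\]
\end{lm}

\Pf Let $\Delta:=V_x(s+\eta)-V_x(s-\eta)$. Both $B(x,e^{-s})$ and $g^{-1}B(g(x),e^{c-s})$
contain $B^-:=B(x,e^{-s-\eta})$ and are contained in $B(x,e^{-s+\eta})$. Conditioning on $B^-$
instead changes each of the two sceneries by a mass at most $1-e^{-\Delta}\le\Delta$, hence by
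a distance at most $2\Delta$. On $B^-$ the maps $y\mapsto\pm e^{s-c}(g(y)-g(x))$ and
$y\mapsto e^s(y-x)$ differ by at most $e^\eta-1\le2\eta$, the sign being that of $g'$. $\Box$
\medskip

Together with \eqref{eq annulus}, this gives for every $C^1$ diffeomorphism $g$ and
$\mu$-almost all $x$
\begin{equation}\label{eq diffeo}
\lim_{L\to\infty}\frac1L\int_0^Ld\big((g\mu)_{g(x),\,s-\log|g'(x)|},\ \mu_{x,s}\big)\,ds=0.
\end{equation}
In particular both properties of Definition \ref{df nondeg} pass from $\mu$ to $g\mu$.

We close the section with two standard facts. The first one is the strong law for bounded
martingale differences, applied along each residue class modulo $m$; see
\cite[Section 2.1]{Ho22}.

\begin{lm}\label{lm martingale}
Let $(\cB_j)$ be an increasing sequence of $\sigma$-algebras on a probability space, let
$m\ge1$, and let $f_j$ be uniformly bounded and $\cB_{j+m}$-measurable. Then
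$\frac1J\sum_{j<J}\big(f_j-E(f_j|\cB_j)\big)\to0$ almost surely.
\end{lm}

The second one says that $n$ symbols of a stationary process give only $o(n)$ information
about an invariant function.

\begin{lm}\label{lm invariant}
Let $\Phi$ be a measure preserving map of a probability space and $\cF$ a $\sigma$-algebra
with $\Phi^{-1}\cF\subset\cF$. Let $z_0$ take finitely many values, and put
$z^n=(z_0\circ\Phi^i)_{0\le i<n}$. Let $\theta$ take values in $[0,1)$ and satisfy
$\theta\circ\Phi=\theta$. Then
\[
\sup_{p\ge0}\ \big(H(\theta_p|\cF)-H(\theta_p|\cF,z^n)\big)=o(n).
\]
\end{lm}

\Pf For an invariant function $\vartheta$, let $a_n(\vartheta):=H(z^n|\cF,\vartheta)$. This
sequence is subadditive because $\Phi^{-n}\cF\subset\cF$, so $a_n(\vartheta)/n$ converges to
its infimum $a(\vartheta)$. Note that $\theta_0$ is constant. Since
$0\le a_n(\theta_0)-a_n(\theta_p)\le p\log2$, we have
$a(\theta_0)=a(\theta_p)\le a_m(\theta_p)/m$ for all $m$ and $p$. Letting $p\to\infty$ and then
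$m\to\infty$ gives $a(\theta_0)\le a(\theta)$. Finally, by symmetry of mutual information,
\[
H(\theta_p|\cF)-H(\theta_p|\cF,z^n)=a_n(\theta_0)-a_n(\theta_p)\le
a_n(\theta_0)-a_n(\theta)=o(n).\quad\Box
\]

\section{Normality for the maps of constant slope}\label{sec slope}

In this section $T$ is a map of slope $\beta$ and $\mu$ is a non-degenerate probability
measure on $[0,1]$. In particular $\mu(S)=0$. We decompose $s\ge0$ as
\[
s=(n(s)+\theta(s))\log\beta,\qquad n(s)\in\Z,\quad\theta(s)\in[0,1),
\]
and call $\theta(s)$ the \textbf{phase}.

Theorem \ref{theo main} rests on two lemmas and a proposition. Since $T$ need not be Markov,
an $n$-lap can be much shorter than $\beta^{-n}$. The first lemma shows that typical points
are nevertheless far from the ends of their laps most of the time. The second lemma shows that
the statistics of an orbit do not change if, at each scale, the point is replaced by a random
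neighbour. The proposition bounds the entropy of these statistics from below.

\begin{lm}\label{lm boundary}
Let $\eps(x,\delta)$ be the upper density of $\{n:d_n(x)\le\delta\beta^{-n}\}$. Then
$\lim_{\delta\to0}\eps(x,\delta)=0$ for $\mu$-almost all $x$.
\end{lm}

\Pf By the theorems of Borel and Fubini, there is $a\in\R$ such that $x-a$ is normal in base
$2$ for $\mu$-almost all $x$. Let $\cD_j$ be the partition into the intervals
$a+2^{-j}[i,i+1)$, $i\in\Z$. Let $\cD_j(x)$ be the atom containing $x$, and $\cD_j^*(x)$ the
closed concentric interval of three times its length. For $\kappa>0$ let $\rho_m(x,\kappa)$ be
the upper density of the set of $j$ such that
\begin{equation}\label{eq heavy}
\mu(B(x,2^{2-j-m}))>\kappa\,\mu(\cD_j(x)).
\end{equation}
We first check that $\rho_m(x,\kappa)\to0$ as $m\to\infty$, almost everywhere. Given $l\ge1$,
we have $B(x,2^{-j-l})\subset\cD_j(x)$ for all $j$ outside a set of density $2^{1-l}$. For
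those $j$, inequality \eqref{eq heavy} implies $\mu_{x,s}([-r,r])>\kappa$ with $r=2^{3+l-m}$,
for all $s$ between $(j+l)\log2$ and $(j+l+1)\log2$. By non-degeneracy
$\limsup_m\rho_m(x,\kappa)\le2^{1-l}$, and $l$ is arbitrary.

For each $x\in(0,1)$ we ignore the finitely many $j$ for which $\cD_j^*(x)$ meets $\{0,1\}$.
For the others, define
\[
n_j=n_j(x):=\max\{n:\cD_j^*(x)\cap S_n=\emptyset\}.
\]
The sequence $n_j$ is non-decreasing. The map $T^{n_j}$ is affine on $\cD^*_j(x)$ and the image
has length $3\cdot2^{-j}\beta^{n_j}\le1$. Hence $n_j\le j\log2/\log\beta$.

Fix $M\ge1$ and let $\ell_M$ be the length of the shortest $M$-lap. Call $j$ \textbf{short} if
$3\cdot2^{-j}\beta^{n_j}<\ell_M$. In that case $T^{n_j}\cD_j^*(x)$ contains at most one point
of $S_M$, so $\cD_j^*(x)$ contains exactly one point $b_j$ of $S_{n_j+M}$. Whether $j$ is
short, and the point $b_j$, depend only on $\cD_j(x)$. Fix $m\ge1$ and consider the
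$\cD_{j+m}$-measurable set
\[
E_j:=\{x:\ j\text{ is short and }b_j\in\cD^*_{j+m}(x)\}.
\]
We divide the short indices into three classes.
\begin{itemize}
\item If $j$ is short and $x\notin E_j$, then $n_{j+m}\ge n_j+M$. Since
$\sum_{j<J}(n_{j+m}-n_j)\le m\,n_{J+m}$, these $j$ have upper density at most
$m\log2/(M\log\beta)$.
\item The $j$ with $x\in E_j$ and $\mu(E_j|\cD_j(x))\le\kappa$ have upper density at most
$\kappa$ almost surely. This is Lemma \ref{lm martingale} for the indicators of these events.
\item If $x\in E_j$, then $E_j\cap\cD_j(x)\subset B(b_j,2^{1-j-m})\subset B(x,2^{2-j-m})$. So
the $j$ with $x\in E_j$ and $\mu(E_j|\cD_j(x))>\kappa$ satisfy \eqref{eq heavy}.
\end{itemize}
The upper density of the short indices is therefore at most
\[
\frac{m\log2}{M\log\beta}+\kappa+\rho_m(x,\kappa).
\]
Since $m$ and $\kappa$ are arbitrary, it tends to $0$ as $M\to\infty$.

Given $n$, let $j=j(n)$ be the least integer with $3\cdot2^{-j}\beta^n\le\ell_M$. If $j$ is not
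short, then $n_j\ge n$, and so $d_n(x)\ge2^{-j}>\ell_M\beta^{-n}/6$. We have
$|j(n)-n\log_2\beta-\log_2(3/\ell_M)|\le1$. Hence $\eps(x,\ell_M/6)$ is at most the upper
density of the short indices times a constant depending only on $\beta$. $\Box$
\medskip

For $x\in\supp\mu$ and $r>0$, a random neighbour of $x$ at scale $r$ is a point with law
\[
K_r(x,\cdot):=\int_0^1\mu\big(\,\cdot\,\big|\,[x-vr,\,x+(1-v)r]\big)\,dv.
\]

\begin{lm}\label{lm exchange}
Let $0<\delta<1$ and let $f:\Sigma_T\to\R$ depend on finitely many coordinates. Then for
$\mu$-almost all $x$
\[
\lim_{L\to\infty}\frac1L\int_0^L\Big(f(\sigma^{n(s)}\ii(x))-
\int f(\sigma^{n(s)}\ii(x'))\,K_{\delta e^{-s}}(x,dx')\Big)ds=0.
\]
\end{lm}

\Pf Suppose that $f$ depends on the first $l$ coordinates. Fix $u\in[0,\log2)$ and
$a\in[0,1)$. Put $s_j:=u+j\log2$ and $f_j:=f\circ\sigma^{n(s_j)}\circ\ii$. Let $\cD_j$ now be
the partition into the intervals $\delta e^{-u}(a+2^{-j}[i,i+1))$, whose length is
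$\delta e^{-s_j}$. These partitions are nested, so by Lemma \ref{lm martingale}, for each $m$,
\[
\frac1J\sum_{j<J}\big(E(f_j|\cD_{j+m})-E(f_j|\cD_j)\big)\to0\qquad\mu\text{-almost everywhere}.
\]
The function $f_j$ is constant on $(n(s_j)+l)$-laps. Thus $E(f_j|\cD_{j+m})(x)=f_j(x)$ whenever
$d_{n(s_j)+l}(x)>2^{-m}\beta^{-n(s_j)}$. By Lemma \ref{lm boundary}, the upper density of the
other $j$ tends to $0$ as $m\to\infty$. Therefore
$\frac1J\sum_{j<J}(f_j-E(f_j|\cD_j))\to0$ almost everywhere.

By Fubini's theorem, for $\mu$-almost all $x$ this holds for almost all $(u,a)$. When $a$ is
uniformly distributed, so is the relative position of $x$ in $\cD_j(x)$. Hence
\[
\int_0^1E(f_j|\cD_j)(x)\,da=\int f_j(x')\,K_{\delta e^{-s_j}}(x,dx').
\]
Integrating over $a$ and $u$, we conclude by dominated convergence. $\Box$
\medskip

Let $N_j\ge j$ be integer valued Borel functions on $[0,1]$, and $L_j:=N_j\log\beta$. Define
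probability measures on $\Sigma_T$ and on $\cP\times[0,1]$ by
\[
\nu_j:=\int\cE_{N_j(x)}(\ii(x))\,d\mu(x),\qquad
R_j:=\int\frac1{L_j(x)}\int_0^{L_j(x)}\delta_{(\mu_{x,s},\theta(s))}\,ds\,d\mu(x),
\]
where $\cE_N(\ii(x))$ is the empirical measure for $\sigma$. The second marginal of $R_j$ is
$\lambda$.

\begin{df}
A \textbf{phase distribution} of $\mu$ at $\beta$ is a limit $R$ of such a sequence $R_j$. If
$(\xi,\theta)$ has law $R$, the \textbf{phase dimension} of $R$ is
\[
\Delta(R):=\liminf_{p\to\infty}\frac{H(\theta_p|\xi)}{p\log2}\in[0,1].
\]
\end{df}

\begin{prop}\label{prop phase}
If $\nu_j\to\nu$ and $R_j\to R$, then $\nu$ is $\sigma$-invariant and
$h(\nu)\ge\Delta(R)\log\beta$.
\end{prop}

\Pf The idea is as follows. Let $x'$ be a random neighbour of $x$, at distance $we^{-s}$.
After $n(s)$ iterations the two points are usually at distance $\beta^{-\theta(s)}w$. So, once
$w$ is known, the next $n$ symbols of the two points together determine the phase with
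precision $\beta^{-n}$. By Lemma \ref{lm invariant}, the symbols of $x$ alone say almost
nothing about the phase. The information must then be carried by the symbols of $x'$, and
these have law $\nu$.

The invariance of $\nu$ is clear, since $N_j\ge j$. Fix $0<\delta<1$. Choose $x$ with law
$\mu$, then $s$ uniformly in $[0,L_j(x)]$, then $x'$ with law $K_{\delta e^{-s}}(x,\cdot)$. Let
$Q_j$ be the joint law of
\[
\xi=\mu_{x,s},\quad\theta=\theta(s),\quad z=\sigma^{n(s)}\ii(x),\quad
w=e^s|x'-x|,\quad \tilde z=\sigma^{n(s)}\ii(x').
\]
These variables range over compact spaces. Passing to a subsequence, we may assume that
$Q_j\to Q$. Under $Q$ the pair $(\xi,\theta)$ has law $R$. We establish five properties of $Q$.
\smallskip

(a) \emph{Almost surely $\xi\in\cP_0$ and $\xi(\{0,\pm1/\beta\})=0$.} If $F$ is bounded and
lower semicontinuous on $\cP$, then by weak convergence and Fatou's lemma
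\[
\int F(\xi)\,dQ\le\int\limsup_{L\to\infty}\frac1L\int_0^LF(\mu_{x,s})\,ds\ d\mu(x).
\]
Take for $F$ the indicator of the open set $\{\xi:\xi([-r,r])<e^{-t}\}$. By \eqref{eq annulus}
and Markov's inequality, the right side is at most $t^{-1}\log(1/r)$. Letting $t\to\infty$ for
each $r\in(0,1)$, we get $\xi\in\cP_0$ almost surely. Next take
$F(\xi)=\xi\{y:e^{-\eta}<\beta|y|<e^\eta\}$ with $0<\eta<\log\beta$. Then
\[
F(\mu_{x,s})\le V_x(s+\log\beta+\eta)-V_x(s+\log\beta-\eta),
\]
so the right side is at most $2\eta$. This excludes atoms at $\pm1/\beta$. Finally
$F(\xi)=\xi((-r,r))$ and non-degeneracy exclude an atom at $0$. From now on we regard $Q_j$ and
$Q$ as measures whose first coordinate lies in $\cP_0$.
\smallskip

(b) \emph{The law of $(\xi,\theta,z)$ is invariant under
$\Phi(\xi,\theta,z):=(M_{\log\beta}\xi,\theta,\sigma z)$.} Applying $\Phi$ amounts to replacing
$s$ by $s+\log\beta$. So the law under $Q_j$ is invariant up to an error $2/j$ in total
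variation. By (a), $\Phi$ is continuous $Q$-almost everywhere.
\smallskip

(c) \emph{Given $\xi$, the variable $w$ is independent of $(\theta,z)$, and $w>0$ almost
surely.} Under $Q_j$, the conditional law of $w$ given $(\xi,\theta,z)$ is the image
$\Gamma(\xi)$ of
\[
\int_0^1\xi\big(\,\cdot\,\big|\,[-v\delta,(1-v)\delta]\big)\,dv
\]
under $y\mapsto|y|$. This measure does not change when $\xi$ is reflected. It is continuous in
$\xi\in\cP_0$: for almost all $v$, the interval has positive $\xi$-measure and its endpoints
are not atoms. So the conditional law under $Q$ is also $\Gamma(\xi)$. By (a), it has no atom
at $0$.
\smallskip

(d) \emph{Both $z$ and $\tilde z$ have law $\nu$.} Under $Q_j$ the law of $z$ is $\nu_j$. For
$\tilde z$, use Lemma \ref{lm exchange} and dominated convergence.
\smallskip

(e) \emph{Let $\eps(\delta):=\int\eps(x,\delta)\,d\mu(x)$. With probability at least
$1-\eps(\delta)$,}
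\begin{equation}\label{eq distance}
|\phi(\tilde z)-\phi(z)|=\beta^{-\theta}w.
\end{equation}
Indeed, let $n=n(s)$. If $d_n(x)>\delta\beta^{-n}$, then $x'\in C_n(x)$ and
$|T^nx'-T^nx|=\beta^ne^{-s}w=\beta^{-\theta}w$. Since \eqref{eq distance} defines a closed set,
the claim follows from Fatou's lemma.
\smallskip

We now compute entropies under $Q$. Let $n$ be large and $p:=\lfloor n\log_2\beta\rfloor$. By
(c), and by Lemma \ref{lm invariant} applied to (b) with $\cF$ generated by $\xi$,
\begin{equation}\label{eq lower}
H(\theta_p|\xi,w,z^n)=H(\theta_p|\xi,z^n)\ge H(\theta_p|\xi)-o(n).
\end{equation}
Choose $\eta>0$ with $Q(w<\eta)\le\delta$. Let $G$ be the event that \eqref{eq distance} holds
and $w\ge\eta$. The words $z^n$ and $\tilde z^n$ confine $\phi(z)$ and $\phi(\tilde z)$ to
intervals of length $\beta^{-n}$. On $G$, the triple $(w,z^n,\tilde z^n)$ therefore confines
$\beta^{-\theta}$ to an interval of length $2\beta^{-n}/\eta$. As $2^p\le\beta^n$, this leaves
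at most $C$ values for $\theta_p$, where $C$ depends only on $\beta$ and $\eta$. Conditioning
also on the indicator of $G$, we get
\begin{equation}\label{eq upper}
H(\theta_p|\xi,w,z^n,\tilde z^n)\le\log2+\log C+(\eps(\delta)+\delta)\,p\log2.
\end{equation}
The difference of the left sides of \eqref{eq lower} and \eqref{eq upper} is at most
$H(\tilde z^n)$, which equals $H_n(\nu)$ by (d). Dividing by $n$ and letting $n\to\infty$, we
obtain
\[
h(\nu)\ge\big(\Delta(R)-\eps(\delta)-\delta\big)\log\beta.
\]
By Lemma \ref{lm boundary}, $\eps(\delta)\to0$ as $\delta\to0$. $\Box$
\medskip

We can now give the criterion and its spectral form.

\begin{theo}\label{theo main}
Let $T$ be a map of slope $\beta>1$ and $\mu$ a non-degenerate probability measure on $[0,1]$.
If $\mu$ is non-resonant at $\beta$, then $\mu$-almost every point is normal for $T$. More
generally, this holds if $\Delta(R)=1$ for every phase distribution $R$ of $\mu$ at $\beta$.
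\end{theo}

We say that $\mu$ \textbf{generates} $P$ at $x$ if $\frac1L\int_0^L\delta_{\mu_{x,s}}ds\to P$.
If $x$ satisfies \eqref{eq annulus}, the arguments of (a) and (b) show that $P$ is carried by
$\cP_0$ and invariant under all $M_u$. A real number $t$ is an \textbf{eigenvalue} of $P$ if
some non-zero $\psi\in L^2(P)$ satisfies $\psi\circ M_u=\e(tu)\psi$ for all $u\ge0$.

\begin{cl}\label{cl HS}
Let $T$ be a map of slope $\beta>1$ and $\mu$ any probability measure on $\R$. Suppose that at
$\mu$-almost every $x$ it generates a distribution $P_x$ such that $P_x(\{\delta_0\})=0$ and no
non-zero integer multiple of $1/\log\beta$ is an eigenvalue of $P_x$. Let $g$ be a $C^1$
diffeomorphism with $g\mu([0,1])=1$. Then $g\mu$-almost every point is normal for $T$.
\end{cl}

For $T=T_\beta$, with $\beta$ a Pisot number and $P_x=P$ ergodic and non-trivial, this is
\cite[Theorem 1.2]{HS}. Sceneries are not identified with their mirror images there. The
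identification is a factor map, so it creates no eigenvalue.
\medskip

\noindent\textbf{Proof of the theorem:} If $\mu$ is non-resonant, then every phase
distribution satisfies
\[
\int F(\xi)\e(q\theta)\,dR=\lim_{j\to\infty}\int A^\mu_{L_j(x)}(x;F,q/\log\beta)\,d\mu(x)=0
\]
for $F\in C(\cP)$ and $q\ne0$. So $\theta$ is uniform and independent of $\xi$, and
$\Delta(R)=1$. It is thus enough to prove the second statement.

By Lemma \ref{lm past} and the continuity of $\phi$, a point $x\notin S$ is normal if all
cluster points of $\cE_N(\ii(x))$ have entropy $\log\beta$. Suppose that this fails on a set
which is not $\mu$-null. Since $H_m$ is continuous, there are $m\ge1$ and $\kappa>0$ such that
\[
X:=\Big\{x:\ \tfrac1mH_m\big(\cE_N(\ii(x))\big)\le\log\beta-\kappa
\text{ for infinitely many }N\Big\}
\]
has positive measure. For $x\in X$ let $N_j(x)$ be the least such $N\ge j$, and for
$x\notin X$ let $N_j(x)=j$. Along a subsequence, $R_j$ converges and the law of
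$\cE_{N_j(x)}(\ii(x))$ under $\mu$ converges to a distribution $\Pi$ on invariant measures.
Then $\nu_j\to\nu:=\int\rho\,d\Pi(\rho)$. The closed set
$\{\rho:H_m(\rho)/m\le\log\beta-\kappa\}$ has $\Pi$-measure at least $\mu(X)$. Hence
\[
h(\nu)=\int h(\rho)\,d\Pi(\rho)\le\log\beta-\kappa\mu(X),
\]
which contradicts Proposition \ref{prop phase}. $\Box$
\medskip

\noindent\textbf{Proof of the corollary:} By \eqref{eq diffeo} it suffices to check the two
properties of Definition \ref{df nondeg} for $\mu$. If $\xi(\{0\})>0$, then
$M_u\xi\to\delta_0$ as $u\to\infty$. By Poincar\'e recurrence and $P_x(\{\delta_0\})=0$, such
$\xi$ form a $P_x$-null set. Hence $\int F_r\,dP_x\to0$ as $r\to0$, and $\mu$ is
non-degenerate.

Let $t=q/\log\beta$ with $q\ne0$, let $F\in C(\cP)$, and put
$F^{(b)}:=\frac1b\int_0^b\e(tu)\,F\circ M_u\,du$. This function is bounded and continuous on
$\cP_0$, since a measure has only countably many atoms. We have
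$A^\mu_L(x;F,t)=A^\mu_L(x;F^{(b)},t)+O(b/L)$, so
\[
\limsup_{L\to\infty}|A^\mu_L(x;F,t)|\le\int|F^{(b)}|\,dP_x.
\]
Since $-t$ is not an eigenvalue, the right side tends to $0$ as $b\to\infty$ by the mean
ergodic theorem. $\Box$
\medskip

If $P_x$ does not depend on $x$, the corollary excludes only countably many $\beta$. Without
any assumption on the statistics of the sceneries, the excluded set is still very small.

\begin{theo}\label{theo zero}
Let $\mu$ be a non-degenerate probability measure on $[0,1]$. There is a set
$E\subset(1,\infty)$ of Hausdorff dimension zero such that, for every $\beta\notin E$ and every
map $T$ of slope $\beta$, $\mu$-almost every point is normal for $T$.
\end{theo}

\Pf By Theorem \ref{theo main} and the separability of $C(\cP)$, it suffices to show that for
each $F\in C(\cP)$ the Borel set
\[
E_F:=\big\{t\in\R:\ \mu\{x:A^\mu_L(x;F,t)\not\to0\}>0\big\}
\]
has dimension zero. Otherwise, by Frostman's lemma, $E_F$ carries a probability measure $\rho$
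of finite $a$-energy for some $a\in(0,1)$. This means that
$\int|\hat\rho(u)|^2|u|^{a-1}du<\infty$ (see \cite[Chapters 2 and 3]{Ma}), so
$\int_{-L}^L|\hat\rho|^2=O(L^{1-a})$. Expanding the square and using the Cauchy--Schwarz
inequality, we get for every $x\in\supp\mu$
\[
\int|A^\mu_L(x;F,t)|^2\,d\rho(t)\le\frac{\|F\|_\infty^2}{L}\int_{-L}^L|\hat\rho(u)|\,du
=O(L^{-a/2}).
\]
This is summable along $L=i^{4/a}$, $i\ge1$, and the ratio of consecutive terms of this
sequence tends to $1$. Hence $A^\mu_L(x;F,t)\to0$ for $\rho$-almost all $t$. By Fubini's
theorem $\rho(E_F)=0$, a contradiction. $\Box$

\section{Normality for invariant measures of another map}\label{sec host}

In this section $U$ is a map of slope $\gamma$, and $\mu$ is an ergodic $U$-invariant
probability measure of positive entropy. It has no atoms, so the coding of $U$ identifies it
with an ergodic measure $\nu$ on $\Sigma_U$. The notations $\Omega$, $\PP$, $\phi$,
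$\nu_\omega$ and $D(\omega)$ of section \ref{sec prelim} now refer to $U$ and $\nu$.

We first describe the sceneries of $\mu$. For integer bases such a description is due to
Hochman \cite{Ho12}; see \cite{HS} for $\beta$-maps.

\begin{lm}\label{lm scenery}
There is a measurable map $G:\Omega\times[0,\log\gamma)\to\cP$ such that almost surely
\[
\lim_{M\to\infty}\frac1M\sum_{m<M}\int_0^{\log\gamma}
d\big(\mu_{\phi(\omega),\,m\log\gamma+u},\ G(\sigma^m\omega,u)\big)\,du=0.
\]
Moreover $\mu$ is non-degenerate.
\end{lm}

\Pf Let $\nu_{\omega,m}$ be the conditional law of $\phi(\omega)$ given
$\omega_{-m},\dots,\omega_{-1}$. It is the image of
$\mu(\,\cdot\,|C(\omega_{-m}\dots\omega_{-1}))$ under $U^m$. By martingale convergence,
$\nu_{\omega,m}\to\nu_\omega$ almost surely. Put
$G_m(\omega,u):=\mu_{\phi(\sigma^{-m}\omega),\,m\log\gamma+u}$.

By Lemma \ref{lm past} and recurrence, for almost all $\omega$ there is $l\ge0$ such that
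$\omega'=\sigma^{-l}\omega$ satisfies $B(\phi(\omega'),\gamma^{-l})\subset\mathrm{int}\,
D(\omega')$. For $m>l$, the map $U^{m-l}$ sends the lap $C(\omega_{-m}\dots\omega_{-l-1})$
affinely onto an interval containing this ball. Therefore
\[
G_m(\omega,u)=(\nu_{\omega',m-l})_{\phi(\omega'),\,l\log\gamma+u}.
\]
The measure $\nu_{\omega'}$ has no atoms and its support contains $\phi(\omega')$. So
$G_m(\omega,u)$ converges for every $u$ to a non-atomic measure $G(\omega,u)$.

The bounded functions
$f_K(\omega):=\sup_{m\ge K}\int_0^{\log\gamma} d(G_m(\omega,u),G(\omega,u))\,du$ thus decrease
to $0$. For $m\ge K$, the $m$-th term in the statement is at most $f_K(\sigma^m\omega)$, and
Birkhoff's theorem gives the first claim. It then also gives, almost everywhere,
\[
\lim_{L\to\infty}\frac1L\int_0^LF_r(\mu_{x,s})\,ds=
\frac1{\log\gamma}\int\!\!\int_0^{\log\gamma}F_r(G(\omega,u))\,du\,d\PP(\omega),
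\]
which tends to $0$ with $r$. $\Box$
\medskip

The measure $\mu$ can be resonant at $\beta$ even if $\beta\not\sim\gamma$, because $(U,\mu)$
may have eigenvalues of its own. This is why we need the second statement of Theorem
\ref{theo main}.

\begin{theo}\label{theo host}
Let $T$ and $U$ be maps of slopes $\beta\not\sim\gamma$, and let $\mu$ be an ergodic
$U$-invariant probability measure of positive entropy. Then $\mu$-almost every point is normal
for $T$. The same holds for $g\mu$, whenever $g$ is a diffeomorphism with H\"older continuous
derivative and $g\mu([0,1])=1$.
\end{theo}

\begin{cl}\label{cl RJ}
Let $T$ and $U$ be maps of slopes $\beta\not\sim\gamma$. If a probability measure is invariant
under both, then its singular part is invariant and has zero entropy for both. In particular,
$T_\beta$ and $T_\gamma$ have a common invariant probability measure with positive entropy for
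one of them only if $\beta$ and $\gamma$ are integers, or $\{\beta,\gamma\}=\{b,b+1\}$ with
$b^2=ub+v$ for some integers $1\le v\le u$.
\end{cl}

For $T=T_\beta$ and $U=T_\gamma$, with $\beta$ a Pisot number and $g$ of class $C^2$, the
theorem is \cite[Theorem 1.10]{HS}.
\medskip

\noindent\textbf{Proof of the theorem:} By Lemma \ref{lm scenery} and \eqref{eq diffeo},
$g\mu$ is non-degenerate. We identify its phase distribution and show that the phase dimension
is $1$.

Let $\varrho:=\log\gamma/\log\beta$ and $c(\omega):=\log|g'(\phi(\omega))|$. For $F\in C(\cP)$
and $q\in\Z$ put
\[
f(\omega):=\frac1{\log\gamma}\int_0^{\log\gamma}F(G(\omega,u))\,\e(qu/\log\beta)\,du.
\]
By \eqref{eq diffeo} and Lemma \ref{lm scenery}, almost surely
\begin{equation}\label{eq twisted}
\lim_{L\to\infty}A_L^{g\mu}\big(g(\phi(\omega));F,q/\log\beta\big)=
\e\Big(-\frac{q\,c(\omega)}{\log\beta}\Big)
\lim_{M\to\infty}\frac1M\sum_{m<M}\e(qm\varrho)f(\sigma^m\omega).
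\end{equation}
The limit on the right exists by Birkhoff's theorem for the product of $\sigma$ with a
rotation. So for every phase distribution $R$ of $g\mu$, whatever the functions $N_j$, the
integral $\int F(\xi)\e(q\theta)\,dR$ is the expectation of \eqref{eq twisted}.

Choose $\omega$ with law $\PP$ and, independently, $m$ uniformly in $\{0,\dots,M-1\}$. Let
$\Lambda$ be a cluster point, as $M\to\infty$, of the laws of
\[
(\omega,\omega',t):=(\omega,\ \sigma^m\omega,\ m\varrho\bmod1)\in\Omega\times\Omega\times\R/\Z.
\]
It is invariant under $\sigma\times\sigma\times\mathrm{id}$. Since $\varrho$ is irrational,
$(\omega',t)$ has law $\PP\times\lambda$ under $\Lambda$. The expectation of
\eqref{eq twisted} equals
\[
\int\e(-qc(\omega)/\log\beta)\,\e(qt)f(\omega')\,d\Lambda.
\]
Here $f$ is only bounded and measurable. But $\omega'$ has law $\PP$ for every $M$, so we may
approximate $f$ in $L^1(\PP)$ by continuous functions when passing to the limit. The functions
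$F(\xi)\e(q\theta)$ determine $R$. Hence $R$ is the law of
\[
\xi=G(\omega',u),\qquad\theta=t+\frac{u-c(\omega)}{\log\beta}\bmod1,
\]
where $(\omega,\omega',t)$ has law $\Lambda$, and $u$ is independent and uniform in
$[0,\log\gamma)$.

Since $g'$ is H\"older continuous, there is an integer $K$ such that the word
$\omega^{Kp}=\omega_0\dots\omega_{Kp-1}$ determines $c(\omega)$ up to $O(2^{-p})$. Given this
word and $u$, the value of $\theta_p$ leaves a bounded number of possibilities for $t_p$.
Therefore
\[
H(\theta_p|\xi)\ge H(\theta_p|\omega',u,\omega^{Kp})\ge H(t_p|\omega',\omega^{Kp})-O(1).
\]
Apply Lemma \ref{lm invariant} to $\sigma\times\sigma\times\mathrm{id}$, with $\cF$ generated
by $\omega'$, with $z_0=\omega_0$, and with the invariant function $t$. It shows that the right
side is $H(t_p|\omega')-o(p)=p\log2-o(p)$. Thus $\Delta(R)=1$, and Theorem \ref{theo main}
applies. $\Box$
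\medskip

\noindent\textbf{Proof of the corollary:} Images and preimages of $\lambda$-null sets under
$T$ and $U$ are null. So both parts of the Lebesgue decomposition of a common invariant measure
are invariant. Suppose that the singular part $\mu_s$ has positive entropy for $U$. Then so do
its ergodic components on a set of positive measure. By the theorem, $\mu_s$ gives positive
mass to the points which are normal for $T$. On the other hand, for $\mu_s$-almost all $x$ the
measures $\cE_N(x)$ converge to the $T$-ergodic component of $\mu_s$ at $x$, which is singular.
This is a contradiction, and the roles of $T$ and $U$ can be exchanged.

Consequently a common invariant measure of positive entropy for $T_\beta$ and $T_\gamma$ can
exist only if their Parry measures coincide. The Parry measure equals $\lambda$ exactly for
integer bases. Two distinct non-integer bases have the same Parry measure if and only if they
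are $b$ and $b+1$ with $b$ as in the statement \cite{BY,HW}. $\Box$

\section{Normality in self-conformal sets}\label{sec conformal}

Let $J$ be a compact interval. Let $f_1,\dots,f_l:J\to J$ have H\"older continuous derivatives
with $0<|f_i'|<1$, and no common fixed point. Given a probability vector $(p_i)$ with positive
entries, the \textbf{self-conformal measure} is the probability measure satisfying
$\mu=\sum_ip_i\,f_i\mu$. We impose no separation condition. For a word $w=w_0\dots w_{m-1}$,
let $f_w:=f_{w_0}\circ\dots\circ f_{w_{m-1}}$, and let $r_w$ be the value of $|f_w'|$ at the
fixed point of $f_w$.

\begin{theo}\label{theo conformal}
Let $T$ be a map of slope $\beta>1$. Suppose that there is no integer $q\ne0$ such that
$q\log r_w/\log\beta\in\Z$ for all words $w$; this is the case if $r_w\not\sim\beta$ for one
word. Let $g$ be a $C^1$ diffeomorphism with $g\mu([0,1])=1$. Then $g\mu$-almost every point is
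normal for $T$.
\end{theo}

For $T_\beta$ with $\beta$ a Pisot number, see \cite{HS,ABS,BKPW}. The disintegration which
removes the overlaps in the proof is borrowed from \cite{ABS}.
\medskip

\Pf Extend each $f_i$ affinely outside $J$ to a $C^1$ diffeomorphism of $\R$. By the usual
distortion estimate, there are $C,\tau>0$ such that
\begin{equation}\label{eq bd}
\big|\log|f_w'(y)|-\log|f_w'(y')|\big|\le C|y-y'|^\tau\qquad\text{for all }w,y,y'.
\end{equation}
Replacing the system by an iterate changes neither $\mu$ nor the hypothesis. Since two of the
maps have different fixed points, we may thus assume that $f_1(J)\cap f_2(J)=\emptyset$.

Let $\omega=\omega_0\omega_1\dots$ have independent letters of law $(p_i)$. Then
$\pi(\omega):=\lim_mf_{\omega^m}(0)$ has law $\mu$. Call two words or sequences equivalent if
they agree after identifying the letters $1$ and $2$. Let $\mu^\omega$ be the conditional law
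of $\pi(\omega)$ given the class of $\omega$. The map $\pi$ is injective on each class, and the
letters $1,2$ occur infinitely often, so $\mu^\omega$ has no atoms almost surely. By Theorem
\ref{theo main} and \eqref{eq diffeo}, it suffices to show that the two conditions of
Definition \ref{df nondeg} hold almost surely for the measure $\mu^\omega$ at the point
$x=\pi(\omega)$.

The function $\psi(\omega):=-\log|f'_{\omega_0}(\pi(\sigma\omega))|$ is positive and H\"older
continuous. Put $y_m:=\pi(\sigma^m\omega)$ and
\[
s_m:=\sum_{i<m}\psi(\sigma^i\omega)=-\log|f'_{\omega^m}(y_m)|.
\]
The measure $\mu^\omega$ is a convex combination of the measures $f_w\mu^{\sigma^m\omega}$, with
$w$ equivalent to $\omega^m$. If such a $w$ differs from $\omega^m$, consider the first letter
where they differ. By \eqref{eq bd}, $f_w(J)$ is at distance at least $c_0e^{-s_m}$ from $x$,
where $c_0>0$ depends only on the system.

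Let $u_0\ge1$ be so large that $e^{1-u_0}<c_0$ and $\eta:=Ce^{\tau(2-u_0)}\le1$. Write each
$s\ge u_0$ as
\[
s=s_m+u_0+u,\qquad0\le u<\psi(\sigma^m\omega).
\]
On $B=B(x,e^{1-s})$ the measure $\mu^\omega$ is a positive multiple of
$f_{\omega^m}\mu^{\sigma^m\omega}$. By \eqref{eq bd}, the map $f_{\omega^m}^{-1}$ sends $B$ into
$B(y_m,e^{2-u_0})$, and $\log|(f_{\omega^m}^{-1})'|$ stays within $\eta$ of $s_m$ on $B$.

It follows first that, with $r_0:=\exp(-1-u_0-\max\psi)$ and $0<r<1$,
\[
\mu^\omega_{x,s}([-r,r])\le\min\Big(1,\
\frac{\mu^{\sigma^m\omega}(B(y_m,r))}{\mu^{\sigma^m\omega}(B(y_m,r_0))}\Big).
\]
The right side is a bounded function of $\sigma^m\omega$ which tends to $0$ almost surely as
$r\to0$. Birkhoff's theorem gives non-degeneracy.

Next, let $F$ be $1$-Lipschitz on $\cP$ and let $t=q/\log\beta$ with $q\ne0$. Put
\[
f(\omega):=\int_0^{\psi(\omega)}F(\mu^\omega_{\pi(\omega),u_0+u})\,\e(t(u_0+u))\,du,\qquad
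A(\omega):=\lim_{M\to\infty}\frac1M\sum_{m<M}\e(ts_m)f(\sigma^m\omega).
\]
The limit exists almost surely, by Birkhoff's theorem for the skew product
$(\omega,y)\mapsto(\sigma\omega,\,y+t\psi(\omega)\bmod1)$. Lemma \ref{lm distortion}, applied
to $f_{\omega^m}^{-1}$, and \eqref{eq annulus}, applied to $\mu^\omega$, give
\begin{equation}\label{eq ten}
\limsup_{L\to\infty}|A_L^{\mu^\omega}(x;F,t)|\le\frac{|A(\omega)|}{\min\psi}+10\eta.
\end{equation}
We have $A(\omega)=\e(t\psi(\omega))A(\sigma\omega)$, so $|A|$ is almost surely constant.
Suppose that this constant is not zero. The Liv\v{s}ic regularity theorem
\cite[Chapter 4]{PP} states that, for a H\"older function $\psi$ and a Bernoulli measure of
full support, a circle valued measurable solution of this equation agrees almost everywhere
with a continuous one. Evaluating along the periodic orbit of $www\dots$, we get
$t\log r_w\in\Z$ for every word $w$, contrary to the hypothesis. Hence $A=0$.

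Letting $u_0\to\infty$ in \eqref{eq ten}, we obtain $A_L^{\mu^\omega}(x;F,t)\to0$. Since
Lipschitz functions are dense in the separable space $C(\cP)$, this proves non-resonance.
$\Box$
\medskip

Three questions are not addressed here. We obtain no rate of equidistribution. Corollary
\ref{cl RJ} says nothing about common invariant measures of zero entropy. Finally, we do not
treat nonlinear images of measures which resonate with $\beta$; for self-similar measures and
Pisot $\beta$, this is done in \cite[Theorem 1.7]{HS}.

\end{document}
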